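\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[dvipsnames]{xcolor}
\usepackage{hyperref}
\definecolor{darkblue}{rgb}{0,0,0.7}
\hypersetup{colorlinks=true,citecolor=darkblue,linkcolor=darkblue,urlcolor=darkblue}
\newcommand{\defn}[1]{\emph{\textcolor{darkblue}{#1}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\res}{\operatorname{res}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
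\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\bg}{\mathbf g}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Asymptotics of Littlewood--Richardson coefficients]
{An asymptotic formula for\\ Littlewood--Richardson coefficients\\ of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an asymptotic formula, with relative error $O(1/n)$, for every
Littlewood--Richardson (LR) coefficient whose three diagrams have
comparable sizes and lie in a fixed neighborhood of the
Vershik--Kerov--Logan--Shepp shape. The coefficient is
$f^\lambda f^\mu f^\nu/(|\mu|!\,|\nu|!)$ times $\exp(n\cF_0+\cF_1)$,
where $\cF_0$ and $\cF_1$ are analytic functions of the three profiles.
To second order, this factor is an infinite Mehler kernel. This gives
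the limit law of the LR coefficient of three independent Plancherel
partitions. Throughout the neighborhood, the coefficient is positive
and its deficit is comparable to the sum of the three dimension
deficits. For products of sufficiently many Schur functions, we prove
the corresponding formula for arbitrary balanced shapes.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Foreword}
The Littlewood--Richardson coefficients are the structure constants of
Schur functions \cite{Mac95}. Their positivity is governed by Horn's
inequalities and the saturation theorem \cite{KT99}. Much less is known
about their size. When the number of rows is fixed and the parts grow,
they are approximated by volumes of polytopes \cite{Hec82,CZ18}, and the
exponential order of these volumes in large rank was found in
\cite{NS24}. A typical irreducible representation of $S_n$, however, has
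about $2\sqrt n$ rows and as many columns, and there the approximation by
volumes is not available.

In that range, the known results concern averages or exponential orders.
Biane found the shape of a typical constituent of an induced
representation \cite{Bia98}, and the fluctuations are Gaussian
\cite{Sni06,BG18}. Belinschi, Guionnet and Huang proved large-deviation
bounds for the largest coefficient near a prescribed shape \cite{BGH22}.
Pak, Panova and Yeliussizov studied the largest LR coefficient and its
relation to the Vershik--Kerov--Logan--Shepp (VKLS) shape \cite{PPY19};
see also \cite{PS26}.

Our starting point is the recent paper of Slonim \cite{Slo26}. It shows
that a Kronecker coefficient is asymptotic to $f^\lambda f^\mu f^\nu/n!$
whenever the three dimensions are $\sqrt{n!}\,e^{-O(\sqrt n)}$. For LR
coefficients it proves a one-sided inequality, and shows that three
dimensions of this order do not even guarantee positivity. We supply the
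missing asymptotic formula. It holds for each individual coefficient in
a fixed neighborhood of the VKLS shape, where the dimensions may be
exponentially smaller than $\sqrt{n!}$. To our knowledge, it is the
first formula for LR coefficients with vanishing relative error on an
open set of limit shapes.

\subsection{The asymptotic formula}
For $\lambda\vdash n$, let $f^\lambda$ be the dimension of the
corresponding irreducible $S_n$-module, and let $\omega_\lambda$ be the
rescaled profile of $\lambda$; see Section~\ref{sec:notation}. The
\defn{VKLS shape} is
\[
 \Omega(x):=\frac2\pi\Bigl(x\arcsin\frac x2+\sqrt{4-x^2}\Bigr)
 \quad(|x|\le2),\qquad \Omega(x):=|x|\quad(|x|\ge2).
\]
We call $\lambda\vdash n$ \defn{$\eps$-round} if
\[
 \sup_x|\omega_\lambda(x)-\Omega(x)|\le\eps,
 \qquad \lambda_1,\ \ell(\lambda)\le(2+\eps)\sqrt n.
\]
Nothing is assumed about the microscopic structure of $\lambda$. With
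$U_j$ denoting the Chebyshev polynomials of the second kind, the
\defn{modes} of $\lambda$ are
\begin{equation}\label{eq:modes}
 a_j(\lambda):=\frac12\int_{\mathbb R}U_{j-1}(x/2)
      \bigl(\omega_\lambda(x)-\Omega(x)\bigr)\,dx\qquad(j\ge2).
\end{equation}
Let $\mu\vdash k$, $\nu\vdash l$, $n=k+l$ and $\theta:=k/n$. Write $\ba$
for the modes of all three partitions. Given $0<\beta<1$, put
\[
 \|\ba\|:=\sum_{j\ge2}\beta^j
   \bigl(|a_j(\lambda)|+|a_j(\mu)|+|a_j(\nu)|\bigr).
\]

\begin{thm}[Asymptotic formula]\label{thm:main}
For every $0<\theta_0\le1/2$, there are $\eps>0$ and $0<\beta<1$ with the
following property. Suppose that $k,l\ge\theta_0n$ and that
$\lambda,\mu,\nu$ are $\eps$-round. Then, uniformly as $n\to\infty$,
\begin{equation}\label{eq:main}
 c^\lambda_{\mu\nu}=\frac{f^\lambda f^\mu f^\nu}{k!\,l!}\,
   \exp\bigl\{n\,\cF_0(\theta,\ba)+\cF_1(\theta,\ba)+O(1/n)\bigr\}.
\end{equation}
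The functions $\cF_0$ and $\cF_1$ are real, do not depend on $n$, and are
given by power series in $\ba$ that converge on a fixed ball. In
particular, all these coefficients are positive for large $n$.
\end{thm}

The two functions are defined in \eqref{eq:F01}. The first is the value
of an explicit action at its critical point, and the second contains
the determinant of its Hessian. Their first terms have a closed form. Put
\begin{gather*}
 \xi_j(\lambda):=\sqrt{j|\lambda|}\;a_j(\lambda),\qquad
 q_j:=\theta^j+(1-\theta)^j,\\
 m_j:=\theta^{j/2}\xi_j(\mu)+(1-\theta)^{j/2}\xi_j(\nu),
\end{gather*}
and, for $0<q<1$, write the \defn{Mehler kernel} as
\[
 \mathsf K_q(\xi,m):=\frac1{\sqrt{1-q}}
   \exp\Bigl\{\frac{\xi^2}2-\frac{(\xi-m)^2}{2(1-q)}\Bigr\}.
\]

\begin{thm}[Gaussian form]\label{thm:gauss}
Under the hypotheses of Theorem~\ref{thm:main},
\begin{equation}\label{eq:gauss}
 c^\lambda_{\mu\nu}=\frac{f^\lambda f^\mu f^\nu}{k!\,l!}\,
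   \prod_{j\ge2}\mathsf K_{q_j}\bigl(\xi_j(\lambda),m_j\bigr)\cdot
   \exp\bigl\{O\bigl(n\|\ba\|^3+n^{-1/2}\bigr)\bigr\}.
\end{equation}
\end{thm}

For example, if $k=l$ and $\|\ba\|=o(n^{-1/2})$, then the ratio of
$c^\lambda_{\mu\nu}$ to $f^\lambda f^\mu f^\nu/(k!\,l!)$ tends to
$\prod_{i\ge1}(1-2^{-i})^{-1/2}\approx1.86$. Random partitions have modes
of order $n^{-1/2}$, so for them the ratio stays random. This is in
contrast with the Kronecker case \cite[Theorem~1.1]{Slo26}.

\begin{cor}[Three random partitions]\label{cor:random}
Let $\lambda\vdash n$, $\mu\vdash k$ and $\nu\vdash l$ be independent and
Plancherel distributed, with $k/n\to\theta\in(0,1)$. Then, in
distribution,
\[
 \frac{k!\,l!\;c^\lambda_{\mu\nu}}{f^\lambda f^\mu f^\nu}
 \longrightarrow
 \prod_{j\ge2}\mathsf K_{q_j}
   \bigl(N_j,\ \theta^{j/2}N_j'+(1-\theta)^{j/2}N_j''\bigr),
\]
where $N_j,N_j',N_j''$ are independent standard normal variables. The
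limit is almost surely finite and positive.
\end{cor}

The limit has second moment $\prod_{j\ge2}(1-q_j)^{-1}$, which is
consistent with the generating function of Harris and Willenbring for
sums of squares of LR coefficients \cite{HW14}.

\subsection{Dimension deficits}
Following \cite{Slo26}, put
\[
 \Delta(\lambda):=\log\frac{\sqrt{|\lambda|!}}{f^\lambda},\qquad
 \delta(\lambda;\mu,\nu):=\log\frac{\sqrt{\binom nk}}{c^\lambda_{\mu\nu}},
\]
and let $D:=\Delta(\lambda)+\Delta(\mu)+\Delta(\nu)$. For positive
coefficients with $k,l\ge\theta_0n$, Theorem~1.4 of that paper gives
$D=O(1+\delta\log n)$. For round partitions we remove the logarithm and
prove the reverse inequality.

\begin{thm}[Equivalence of deficits]\label{thm:deficits}
For every $0<\theta_0\le1/2$, there are $\eps,c,C>0$ such that, for large
$n$, for $k,l\ge\theta_0n$, and for all $\eps$-round $\lambda,\mu,\nu$,
\[
 cD\le\delta(\lambda;\mu,\nu)\le CD.
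\]
\end{thm}

A \defn{Plancherel sequence} \cite{PPY19} is a sequence of partitions with
$\Delta(\lambda)=O(\sqrt{|\lambda|})$. It is eventually $\eps$-round as
soon as its first rows and columns have length at most
$(2+\eps)\sqrt{|\lambda|}$. For three such sequences of comparable sizes,
Theorem~\ref{thm:deficits} gives
\[
 c^\lambda_{\mu\nu}=\sqrt{\tbinom nk}\;e^{-\Theta(\sqrt n)}.
\]
The vanishing examples in \cite[Theorem~1.5]{Slo26} are built by
attaching a long row. We see that a long row or column is the only
possible reason for three Plancherel sequences to have a smaller
coefficient.

\subsection{Arbitrary shapes with many factors}
A partition $\lambda$ is \defn{$B$-balanced} if
$\lambda_1,\ell(\lambda)\le B\sqrt{|\lambda|}$. Let
$c^\lambda_{\mu^1\cdots\mu^m}$ be the coefficient of $s_\lambda$ in
$s_{\mu^1}\cdots s_{\mu^m}$. When each factor is a small fixed fraction of
the whole, roundness is not needed.

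\begin{thm}[Many factors]\label{thm:many}
For every $B\ge1$, there is $\theta_*>0$ with the following property. Fix
$\theta_0>0$. Let $\lambda\vdash n$ and $\mu^i\vdash k_i$ be
$B$-balanced, where $k_1+\dots+k_m=n$ and $\theta_0\le k_i/n\le\theta_*$.
Then, uniformly as $n\to\infty$,
\[
 c^\lambda_{\mu^1\cdots\mu^m}
   =f^\lambda\prod_{i=1}^m\frac{f^{\mu^i}}{k_i!}\cdot
    \exp\bigl\{n\,\cF_0+\cF_1+O(1/n)\bigr\}.
\]
The real numbers $\cF_0,\cF_1$ are given by \eqref{eq:F01}, and depend
only on the profiles and on the proportions $k_i/n$.
\end{thm}

The constants $\eps$ and $\theta_*$ are small, and we have not computed
them. Our results do not cover two factors far from the VKLS shape, or
Plancherel sequences with long rows. In particular, they restrict but do
not settle the variant of \cite[Conjecture~4.16]{PPY19} left open in
\cite[Remark~7.2]{Slo26}.

\subsection{Proof idea}
The Hall inner product is a Gaussian integral over the power sums. By
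the Cauchy identity, the integral for $c^\lambda_{\mu\nu}$ is concentrated
near the point $p=(\sqrt n,0,0,\ldots)$. This step plays the role that
character orthogonality plays in \cite{Slo26}. The integrand oscillates,
and the cancellation can be exponentially large. Upper bounds on
characters, such as those in \cite{FS11,Tey26}, therefore do not
evaluate it. We need the logarithm of a Schur function on a complex
neighborhood of that point, of radius proportional to $\sqrt n$.

Individual Taylor coefficients of this logarithm are cumulants of
characters, whose order was determined in \cite{Sni06}. We express all
of them through one quadratic differential equation. The derivation
adapts two classical constructions: the factorization solution of the
Toda flow \cite{Sym82}, and the Baker function of a tau function
\cite{SW85}. Comparison with the Burgers equation then bounds the
coefficients up to a degree proportional to $\sqrt n$.

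A Schur function has degree $n$, so these bounds do not directly exclude
zeros. The main step is to apply them to an approximate inverse of the
Jacobi--Trudi matrix, whose entries have size only $e^{O(\sqrt n)}$.
This gives a zero-free region. A similar link between zeros and
asymptotics appears for unitary integrals in \cite{GGN14}. For round
partitions, our region allows an arbitrarily slow exponential decay of
the higher power sums, and this is what makes two factors of comparable
size accessible. A saddle-point argument completes the proof.

\subsection{Structure of the paper}
Notation is fixed in Section~\ref{sec:notation}, and
Section~\ref{sec:background} contains the facts about the VKLS shape that
we use. Sections~\ref{sec:flow} and~\ref{sec:zeros} treat the logarithm
of a single Schur function. Section~\ref{sec:integral} sets up the
Gaussian integral and the saddle-point lemma. The results stated above
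are proved in Section~\ref{sec:proofs}.

\section*{Declaration of AI use}
The statements, proofs and text of this paper were produced by an AI
system. The proofs have not been checked by an independent reader.

\section{Basic definitions and notation}\label{sec:notation}

\subsection{Partitions and profiles}
The cell $\square=(i,j)$ of a Young diagram has \defn{content}
$c(\square):=j-i$. We regard it as the square $[i-1,i]\times[j-1,j]$. For
$\lambda\vdash n$, the map $(i,j)\mapsto(j-i,\,j+i)/\sqrt n$ sends the
diagram to the region between the graph of $|x|$ and the graph of the
\defn{profile} $\omega_\lambda$. This region has area $2$, as does the
region between $|x|$ and $\Omega$. We write
$(x)_m:=x(x-1)\cdots(x-m+1)$.

\subsection{Normalized Schur functions}
We view $s_\lambda=s_\lambda(p_1,p_2,\ldots)$ as a polynomial in the power
sums. The letter $\eta$ denotes a partition with all parts at least two,
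and $z_\eta:=\prod_jj^{d_j}d_j!$ if the part $j$ occurs $d_j$ times. For
$\lambda\vdash n$, put
$\Sigma_\lambda(\eta):=(n)_{|\eta|}\,\chi^\lambda(\eta\,1^{n-|\eta|})/f^\lambda$,
which is zero for $|\eta|>n$. The Frobenius formula
\cite[Chapter~I, \S7]{Mac95} reads
\begin{equation}\label{eq:frobenius}
 s_\lambda=\frac{f^\lambda}{n!}\sum_\eta
    \frac{\Sigma_\lambda(\eta)}{z_\eta}\,p_\eta\,p_1^{n-|\eta|}.
\end{equation}
For a complex sequence $t=(t_j)_{j\ge2}$ and for $\hbar>0$, define
\begin{align}
 Z_\lambda(t;\hbar)
  &:=\frac{s_\lambda(1/\hbar,\,t_2/\hbar,\,t_3/\hbar,\ldots)}
         {s_\lambda(1/\hbar,0,0,\ldots)}
   =\sum_\eta\frac{\Sigma_\lambda(\eta)}{z_\eta}\,
        \hbar^{|\eta|-\ell(\eta)}\,t_\eta,\label{eq:Z}\\
 H_\lambda(x;\hbar)
  &:=x\prod_{\square\in\lambda}
     \Bigl(1-\frac{\hbar^2}{(x-\hbar c(\square))^2}\Bigr).\label{eq:H}
\end{align}
The argument $\hbar$ is omitted when $\hbar=|\lambda|^{-1/2}$. We also put
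\[
 \|t\|_\rho:=\sum_{j\ge2}\rho^j|t_j|,\qquad z\circ t:=(z^jt_j)_{j\ge2}.
\]
Thus $Z_\lambda(z\circ t;\hbar)$ is a polynomial in $z$ of degree at most
$|\lambda|$, with constant term one. The letters $c,C$ denote positive
constants that depend only on the fixed parameters and may change from
line to line.

\section{Background results and constructions}\label{sec:background}

This section recalls three classical facts and derives the elementary
estimates that we need. The function $H_\lambda$ is expressed through
the modes. We then bound the effect of moving one row, and bound
$Z_\lambda$ by means of the dimension deficit.

\subsection{The VKLS shape}
We use the following results.
\begin{enumerate}
\item[(P1)] For a sequence of $B$-balanced partitions $\lambda\vdash n$,
one has $\Delta(\lambda)=o(n)$ if and only if $\omega_\lambda\to\Omega$
uniformly. This is the variational theorem for the hook integral
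\cite{LS77,VK85}.
\item[(P2)] There is $c>0$ such that $\Delta(\lambda)\ge c\sqrt n$ for
all large $n$ and all $\lambda\vdash n$ \cite{VK85}.
\item[(P3)] Under the Plancherel measure $(f^\lambda)^2/n!$ and for
every $\eps>0$, the partition $\lambda$ is $\eps$-round with probability
tending to one \cite{VK85}. Any finitely many of the $\xi_j(\lambda)$
converge jointly to independent standard normal variables. This is
Kerov's theorem \cite[Theorem~7.1]{IO02}.
\end{enumerate}

\subsection{Profiles and modes}
For $N\ge\ell(\lambda)$, the product \eqref{eq:H} telescopes along rows:
\begin{equation}\label{eq:H-rows}
 H_\lambda(x;1)=(x+N)\prod_{i=1}^N\frac{x-\lambda_i+i-1}{x-\lambda_i+i},
 \qquad H_\lambda(x;\hbar)=\hbar H_\lambda(x/\hbar;1).
\end{equation}
With $\hbar=|\lambda|^{-1/2}$, each cell adds the tent function
$\max(\hbar-|y-\hbar c(\square)|,0)$ to $(\omega_\lambda(y)-|y|)/2$. Two
integrations by parts give
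\begin{equation}\label{eq:H-profile}
 \log\frac{H_\lambda(x)}x
   =-\frac12\int\frac{\omega_\lambda(y)-|y|}{(x-y)^2}\,dy.
\end{equation}
For $x\notin[-2,2]$, define $w=w(x)$ by $x=w+1/w$ and $|w|>1$. Since
$\Omega''/2$ is the arcsine density on $[-2,2]$, the right side of
\eqref{eq:H-profile} with $\Omega$ in place of $\omega_\lambda$ equals
$\log(w/x)$. Now differentiate the expansion
$1/(x-y)=\sum_{j\ge1}U_{j-1}(y/2)\,w^{-j}$ in $x$. The term $j=1$ drops
out because the two areas agree, and we obtain
\begin{equation}\label{eq:H-modes}
 H_\lambda=H_{a(\lambda)},\qquad\text{where}\quad
 H_a:=w\exp\Bigl\{-\frac1{w-w^{-1}}\sum_{j\ge2}j\,a_jw^{-j}\Bigr\}.
\end{equation}
If $\lambda$ is $\eps$-round and $\eps\le1$, then
\begin{equation}\label{eq:mode-bound}
 |a_j(\lambda)|\le3\eps\,j\,w(2+\eps)^j .
\end{equation}
Here $w(2+\eps)\to1$ as $\eps\to0$. So for fixed $\beta<1$ and small
$\eps$, the identity \eqref{eq:H-modes} holds for $|w|\ge1/\beta$, and
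$\sum_j\beta^j|a_j(\lambda)|=O(\eps)$.

\subsection{Moving one row}
A partition $\lambda\subseteq(N^N)$ is encoded by the $N$ distinct numbers
$\ell_i:=\lambda_i+N-i$ in $\{0,\ldots,2N-1\}$. A \defn{neighbor}
$\lambda^*$ of $\lambda$ is obtained by replacing one $\ell_i$ by an unused
element of this set.

\begin{lemma}\label{lem:move}
For large $n$, the inequality
\begin{equation}\label{eq:move}
 s_{\lambda^*}(\sqrt n,0,0,\ldots)\le
   e^{L\sqrt n}\,s_\lambda(\sqrt n,0,0,\ldots)
\end{equation}
holds for all neighbors of $\lambda\vdash n$ in each of the following cases.
\begin{enumerate}
\item[(a)] The number $L>0$ is arbitrary, $\eps$ is small in terms of $L$,
the partition $\lambda$ is $\eps$-round, and
$N=\lfloor(2+\eps)\sqrt n\rfloor$.
\item[(b)] The partition $\lambda$ is $B$-balanced,
$N=\lfloor B\sqrt n\rfloor$, and $L$ is large in terms of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
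Put $\hbar:=n^{-1/2}$. For any partition in the box, the dimension formula
gives
\[
 s_\lambda(\sqrt n,0,\ldots)=n^{|\lambda|/2}
   \prod_{i<j}(\ell_i-\ell_j)\Big/\prod_i\ell_i!.
\]
Suppose that $\ell_h$ is replaced by $\ell$. By Stirling's formula, the
logarithm changes by $\sqrt n\,(V(\ell)-V(\ell_h))+O(\log n)$, where
\[
 V(\ell):=\hbar\sum_{i\ne h}\log|\hbar(\ell-\ell_i)|
     -\hbar\ell\log(\hbar\ell)+\hbar\ell .
\]
The differences in the sum are distinct nonzero integers. The terms with
$\hbar|\ell-\ell_i|\le\sigma\le1/2$ therefore contribute
$O(\sigma\log(1/\sigma))$. In particular $V=O_B(1)$, which proves (b).

For (a), let $\eps\to0$, $n\to\infty$ and $\hbar(\ell-N)\to x\in[-2,2]$.
The measures $\hbar\sum_i\delta_{\hbar(\ell_i-N)}$ converge weakly to the
density $(1-\Omega'(y))/2=\pi^{-1}\arccos(y/2)$ on $[-2,2]$. By the bound
on the near terms, $V(\ell)$ converges to
\[
 \frac1\pi\int_{-2}^2\log|x-y|\arccos\frac y2\,dy-(x+2)\log(x+2)+(x+2).
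\]
This function of $x$ is continuous. After an integration by parts, its
derivative on $(-2,2)$ is
$-\pi^{-1}\int_{-2}^2\log|x-y|\,(4-y^2)^{-1/2}\,dy=0$. Hence it is
constant. The same argument applies to $V(\ell_h)$, so
$V(\ell)-V(\ell_h)\to0$ uniformly.
\end{proof}

\subsection{A bound from the Cauchy identity}
Put $\psi(y):=y-1-\log y$.

\begin{lemma}\label{lem:cauchy}
For every $\lambda\vdash n$, every complex sequence $t$, and every $\sigma>0$,
\[
 |Z_\lambda(t)|\le2n^{1/4}\exp\Bigl\{\Delta(\lambda)
   +\frac n2\,\psi(\sigma)
   +\frac n2\sum_{j\ge2}\frac{\sigma^j|t_j|^2}j\Bigr\}.
\]
\end{lemma}
\begin{proof}
The Cauchy identity gives
$|s_\lambda(p)|^2\le\exp(\sum_{j\ge1}|p_j|^2/j)$. Take
$p_1=\sqrt{\sigma n}$ and $p_j=\sigma^{j/2}\sqrt n\,t_j$. By homogeneity,
$s_\lambda(p)=(\sigma n)^{n/2}f^\lambda Z_\lambda(t)/n!$. It remains to use
$n!\le e\sqrt n\,(n/e)^n$.
\end{proof}

\section{The logarithm of a Schur function}\label{sec:flow}

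Here we study $\log Z_\lambda$ as a formal power series. We show that it is
generated from $H_\lambda$ by a quadratic flow on difference operators.
A majorant for the flow bounds the coefficients of degree $O(1/\hbar)$.
This produces the two functions $\Phi_0,\Phi_1$ from which $\cF_0,\cF_1$
are built.

\subsection{A flow on difference operators}
Let $\cK$ be the field of germs of meromorphic functions at $x=\infty$.
For $f\in\cK$, let $f_+$ be its polynomial part, let $f_-:=f-f_+$, and let
$\res f$ be its coefficient of $1/x$. Let $\cA$ consist of the formal series
$A=\sum_{s\ge0}A_s(x)z^s$ with $A_s\in\cK$. It is an associative algebra
under the product
\[
 (fz^i)\star(gz^j):=f(x+j\hbar/2)\,g(x-i\hbar/2)\,z^{i+j}.
\]
We apply $\res$ and the two projections coefficientwise. The series with
$A=A_+$ form a subalgebra, and so do those with $A=A_-$. The bracket
$\{A,B\}:=(A\star B-B\star A)/\hbar$ is given by
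\begin{multline}\label{eq:bracket}
 \{fz^i,gz^j\}=z^{i+j}\int_{-1/2}^{1/2}
   \bigl[\,j\,f'(x+j\hbar u)\,g(x-i\hbar u)\\
        -i\,f(x+j\hbar u)\,g'(x-i\hbar u)\bigr]\,du .
\end{multline}
This makes sense for all $\hbar\in\CC$, including zero, and is even in
$\hbar$.

Let $H\in\cK$ have at most a simple pole, and fix $t$. Define
$Y(\tau)\in\cA$ by
\begin{equation}\label{eq:flow}
 \partial_\tau Y=\{Y_-,Y\},\qquad
 Y(0)=X:=\sum_{j\ge2}\frac{t_j}j\,(Hz)^{\star j}.
\end{equation}
This determines each $Y_s$ from the coefficients of lower degree, as a
polynomial in $\tau$. Put
\begin{equation}\label{eq:Fs}
 F_s(H,t,\hbar):=-\frac1s\int_0^1\res Y_s(\tau)\,d\tau\qquad(s\ge2).
\end{equation}
Then $F_s$ is a polynomial with rational coefficients in $\hbar^2$, in $t$,
and in finitely many Laurent coefficients of $H$. It satisfies
$F_s(H,z\circ t,\hbar)=z^sF_s(H,t,\hbar)$.

\begin{prop}\label{prop:flow}
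For every partition $\lambda$ and every $\hbar>0$, as formal power series
in $z$,
\[
 \log Z_\lambda(z\circ t;\hbar)
   =\hbar^{-2}\sum_{s\ge2}F_s\bigl(H_\lambda(\,\cdot\,;\hbar),t,\hbar\bigr)\,z^s .
\]
\end{prop}

The part linear in $t$ is Frobenius's residue formula for the character
of one cycle, in the form used in \cite{Bia03}.

\begin{proof}
Replacing $x$ by $x/\hbar$ and $t_j$ by $\hbar^{j-1}t_j$ reduces the claim
to $\hbar=1$. Indeed, this multiplies $Y$ by $1/\hbar$, and multiplies
residues by a further factor $1/\hbar$. So let $\hbar=1$ and
$H:=H_\lambda(\,\cdot\,;1)$. The algebra $\cA$ acts on $\cK[[z]]$ by
\[
 (fz^j\cdot g)(x):=z^jf(x-j/2)\,g(x-j).
\]

\smallskip
\noindent\emph{A vector with polynomial image.}
Fix $N\ge\max(\ell(\lambda),1)$, put $\ell_i:=\lambda_i+N-i$, and define
\[
 e_m(x):=\frac{(x+N-\frac12)_m}{\prod_{i=1}^N(x+N-\frac12-\ell_i)}
 \qquad(m\ge0).
\]
By \eqref{eq:H-rows}, we have $Hz\cdot e_m=z\,e_{m+1}$. Hence
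$\exp(X)\cdot e_m=\sum_dE_dz^de_{m+d}$, where
$\sum_dE_du^d:=\exp(\sum_{j\ge2}t_ju^j/j)$.

In the rest of the proof, symmetric functions are evaluated at $p_1=1$
and $p_j=z^jt_j$ for $j\ge2$. At the $i$th zero of the common denominator,
the numerator of $\exp(X)\cdot e_m$ equals
\[
 \sum_dE_dz^d(\ell_i)_{m+d}=\ell_i!\;h_{\ell_i-m},
\]
where $h_a$ is the complete symmetric function. Let
$e:=e_N+\sum_{j=1}^NP_je_{N-j}$ with $P_j\in\CC[[z]]$. All coefficients of
$\exp(X)\cdot e$ are polynomials in $x$ provided that
\[
 h_{\lambda_i-i}+\sum_{j=1}^NP_j\,h_{\lambda_i-i+j}=0\qquad(1\le i\le N).
\]
By Jacobi--Trudi, this system has determinant $s_\lambda$, which is a unit
of $\CC[[z]]$. Take its solution. Cramer's rule gives
$P_1=-s_{\lambda/(1)}/s_\lambda=-\partial_{p_1}\log s_\lambda$. Now
$e_N=1+|\lambda|/x+O(x^{-2})$ and $e_{N-j}=x^{-j}+O(x^{-j-1})$. So
$e=1+O(1/x)$, and the homogeneity of $s_\lambda$ gives
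\begin{equation}\label{eq:res-e}
 \res e=|\lambda|-\partial_{p_1}\log s_\lambda
       =z\partial_z\log Z_\lambda(z\circ t;1).
\end{equation}

\smallskip
\noindent\emph{Factorization.}
Define $G_\pm(\tau)\in\cA$ by $G_\pm(0)=1$ and
\[
 \partial_\tau G_-=Y_-\star G_-,\qquad
 \partial_\tau G_+=G_+\star Y_+ .
\]
The coefficients of $G_--1$ are $O(1/x)$. Those of $G_+$ and $G_+^{-1}$
are polynomials. Equation~\eqref{eq:flow} gives
$Y=G_-\star X\star G_-^{-1}$, and therefore
\[
 \partial_\tau(G_+\star G_-)=G_+\star Y\star G_-=G_+\star G_-\star X.
\]
Thus $G_+\star G_-=\exp(\tau X)$. At $\tau=1$, the series
$G_-\cdot e=G_+^{-1}\cdot\exp(X)\cdot e$ has polynomial coefficients. It
is also $1+O(1/x)$, so it equals $1$.

A product of two germs that are $O(1/x)$ has no residue, and residues
are unchanged by shifts. It follows that $\res e=-\res G_-(1)$ and that
$\partial_\tau\res G_-=\res Y$. Together with \eqref{eq:res-e}, this gives
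\[
 z\partial_z\log Z_\lambda(z\circ t;1)=-\int_0^1\res Y\,d\tau,
\]
which is the assertion.
\end{proof}

\begin{example}
Take $\lambda=(2)$ and $\hbar=1$, and let only $t_2$ be nonzero. Then
$H=(x+1)(x-2)/(x-1)$ and
\[
 X=\frac{t_2z^2}2\cdot\frac{(x+\frac32)(x+\frac12)(x-\frac52)}{x-\frac12}.
\]
One finds $\res X=-2t_2z^2$ and $\res\{X_-,X\}=4t_2^2z^4$. Hence $F_2=t_2$
and $F_4=-t_2^2/2$, in agreement with $Z_\lambda(t;1)=1+t_2$.
\end{example}

\subsection{A majorant}
Fix a compact real interval $I$ and $\kappa>0$. Let $\cH=\cH(I,\kappa)$ be
the Banach space of functions that are holomorphic for
$\dist(x,I)>\kappa$, have at most a simple pole at infinity, and have
finite norm
\[
 \|H\|:=\sup\{|H(x)|:\kappa<\dist(x,I)<6\kappa\}.
\]

\begin{lemma}\label{lem:majorant}
Let $1\le M<\rho_1$. There are $r_0,C>0$, depending only on
$I,\kappa,M,\rho_1$, such that
\[
 \sum_{s\le\kappa/|\hbar|}|F_s(H,t,\hbar)|\le C\|t\|_{\rho_1}
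\]
whenever $\|H\|\le M$, $\|t\|_{\rho_1}\le r_0$ and
$\hbar\in\CC\setminus\{0\}$.
\end{lemma}
\begin{proof}
Discard all terms of degree greater than $K:=\kappa/|\hbar|$ in $z$. For
$s\le K$, put
\[
 \cD_s:=\bigl\{x:2\kappa+s|\hbar|/2<\dist(x,I)<5\kappa-s|\hbar|/2\bigr\},
 \qquad |f|_s:=\sup_{\cD_s}|f|.
\]
Every coefficient of degree $s$ that occurs below is holomorphic outside
the inner boundary of $\cD_s$.

Such a function satisfies $|f_-|_s\le C_0|f|_s$ and $|\res f|\le C_0|f|_s$,
where $C_0=C_0(I,\kappa)$. To see this, note that $\cD_s$ contains the
curves at distances $3\kappa$ and $4\kappa$ from $I$. Where
$\dist(x,I)\ge7\kappa/2$, we bound $f_-$ by its Cauchy integral over the
first curve. Elsewhere, we bound $f_+$ by its Cauchy integral over the
second curve and use $f_-=f-f_+$.

To $A\in\cA$ associate the formal series
\[
 \cM_A(\sigma):=\sum_{s\le K}e^{s\sigma}\sum_{m\ge0}
    \bigl|A_s^{(m)}\bigr|_s\,\frac{\sigma^m}{m!},
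\]
and write $\preceq$ for coefficientwise inequality. A shift by at most
$j|\hbar|/2$ maps $\cD_{i+j}$ into $\cD_i$. Also,
$\cM_A'=\cM_{\partial_xA}+\cM_{z\partial_zA}$, and the projections commute
with $\partial_x$. The Leibniz rule and \eqref{eq:bracket} now give
\[
 \cM_{A\star B}\preceq\cM_A\cM_B,\qquad
 \cM_{\{A,B\}}\preceq\cM_A'\cM_B',\qquad
 \cM_{A_-}\preceq C_0\cM_A .
\]
Cauchy's estimates give
$\cM_{Hz}\preceq\phi(\sigma):=Me^\sigma/(1-\sigma/\kappa)$. Consequently,
\[
 \cM_X'\preceq V_0:=\sum_{j\ge2}|t_j|\,\phi^{j-1}\phi' .
\]
Choose $0<\sigma_0<\kappa$ with $\phi(\sigma_0)\le\rho_1$. Then
$V_0(\sigma_0)\le C\|t\|_{\rho_1}$.

Put $\cM(\tau,\sigma):=\sum_d\tau^d\cM_{[\tau^d]Y}(\sigma)$. By
\eqref{eq:flow}, we have $\partial_\tau\cM\preceq C_0(\partial_\sigma\cM)^2$.
Induction on the degree in $\tau$ shows that
$\partial_\sigma\cM\preceq V$, where $V$ is the formal solution of the
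Burgers equation
\[
 \partial_\tau V=2C_0V\partial_\sigma V,\qquad V(0,\sigma)=V_0(\sigma).
\]
This solution satisfies $V=V_0(\sigma+2C_0\tau V)$. Starting from zero,
the iterates of this equation increase coefficientwise to $V$. Choose
$r_0$ so small that $2C_0V_0(\sigma_0)\le\sigma_0$. Then every iterate is
at most $V_0(\sigma_0)$ at $(\tau,\sigma)=(1,0)$, and so is $V$. Finally,
\eqref{eq:Fs} gives
\[
 \sum_{s\le K}|F_s|\le C_0\,\partial_\sigma\cM(1,0)
   \le C_0V_0(\sigma_0).\qedhere
\]
\end{proof}

\subsection{The two leading terms}
Put $\rho:=\rho_1^3$, and let $\|H\|\le M$ and $\|t\|_\rho\le r_0$. Applying
Lemma~\ref{lem:majorant} to $\rho_1\circ t$ gives
\begin{equation}\label{eq:Fs-decay}
 |F_s(H,t,\hbar)|\le C\rho_1^{-s}\qquad(|\hbar|\le\kappa/s).
\end{equation}
The coefficient of $\hbar^{2d}$ in $F_s$ is therefore at most
$C\rho_1^{-s}(s/\kappa)^{2d}$ in absolute value. So the series
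\begin{equation}\label{eq:Phi}
 \Phi_0(H,t):=\sum_{s\ge2}F_s(H,t,0),\qquad
 \Phi_1(H,t):=\sum_{s\ge2}[\hbar^2]\,F_s(H,t,\hbar)
\end{equation}
converge uniformly. They define bounded holomorphic functions of $(H,t)$,
which vanish at $t=0$ and do not involve $\hbar$.

At $\hbar=0$, one has $\res\{fz^i,gz^j\}=(i+j)\res(f'g)\,z^{i+j}$. The
expansion $Y=X+\tau\{X_-,X\}+\cdots$ thus gives
\begin{equation}\label{eq:Phi-second}
 \Phi_0(H,t)=-\sum_j\frac{t_j}{j^2}\res H^j
   -\frac12\sum_{i,j}\frac{t_it_j}{ij}\res\bigl((H^i)_-'\,H^j\bigr)
   +O(\|t\|_\rho^3).
\end{equation}

Now let $I=[-2,2]$, and suppose that $\|w\|<M$. Choose $\beta<1$ such that
$|w|>1/\beta$ whenever $\dist(x,I)\ge\kappa$, and put
$\|a\|:=\sum_j\beta^j|a_j|$. The map $a\mapsto H_a\in\cH$ in
\eqref{eq:H-modes} is holomorphic for this norm.

\begin{lemma}\label{lem:quadratic}
Near $a=0$ and $t=0$,
\[
 \Phi_0(H_a,t)=\sum_{j\ge2}\Bigl(a_jt_j-\frac{t_j^2}{2j}\Bigr)
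    +O\bigl((\|a\|+\|t\|_\rho)^3\bigr).
\]
\end{lemma}
\begin{proof}
We compute the residues in \eqref{eq:Phi-second} using
$dx=(w-w^{-1})\,dw/w$. For $j\ge2$ this gives $\res w^j=0$, and the part
of $\res H_a^j$ that is linear in $a$ equals $-j^2a_j$. Since $w^i+w^{-i}$
is a polynomial in $x$, we have $(w^i)_-=-w^{-i}$. Hence
$\res((w^i)_-'\,w^j)$ equals $j$ if $i=j$ and is zero otherwise.
\end{proof}

\section{A zero-free region}\label{sec:zeros}

We now pass from formal series to values. Lemma~\ref{lem:majorant}
controls only the first $O(\sqrt n)$ degrees of $\log Z_\lambda$. We use
these degrees to build an approximate inverse of the Jacobi--Trudi
matrix. The absence of zeros then controls all the remaining degrees.

\begin{thm}\label{thm:zeros}
In each of the following cases there is $r_1>0$ such that, for large
$n$ and all $\|t\|_\rho\le r_1$, one has $Z_\lambda(t)\ne0$ and
\begin{equation}\label{eq:logZ}
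 \log Z_\lambda(t)=n\,\Phi_0(H_\lambda,t)+\Phi_1(H_\lambda,t)+O(1/n),
\end{equation}
uniformly in $t$ and in $\lambda\vdash n$.
\begin{enumerate}
\item[(a)] The number $\rho>1$ is arbitrary, and $\lambda$ is
$\eps$-round for a suitable $\eps=\eps(\rho)>0$.
\item[(b)] The partition $\lambda$ is $B$-balanced, and $\rho=\rho(B)$ is
sufficiently large.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\hbar:=n^{-1/2}$ and $\rho_1:=\rho^{1/3}$.

\smallskip
\noindent\emph{Choice of parameters.}
Take $N$ and $L$ as in Lemma~\ref{lem:move}. We choose $I$, $\kappa$ and
constants $M'<M<\rho_1$ so that $[-N\hbar,N\hbar]$ lies within distance
$\kappa/2$ of $I$, and
\begin{equation}\label{eq:parameters}
 \|H_\lambda\|\le M',\qquad L<\kappa\log\rho_1 .
\end{equation}
In case (a), take $I:=[-2,2]$, and take $\kappa$ so small that
$\|w\|<\rho_1$. This is possible because $|w|\to1$ near $I$. Choose
$M',M$ between $\|w\|$ and $\rho_1$. All the requirements then hold for
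small $\eps$, by \eqref{eq:H-modes}, \eqref{eq:mode-bound} and
Lemma~\ref{lem:move}(a). In case (b), take $I:=[-B,B]$ and $\kappa:=1$.
By \eqref{eq:H-profile} and Lemma~\ref{lem:move}(b), both $\|H_\lambda\|$
and $L$ are bounded in terms of $B$, so it suffices to take $\rho$ large.

Let $K:=\kappa\sqrt n$, and let $r_1\le r_0$ be a small constant to be
fixed below. For the next two steps, assume only that
$\|t\|_{\rho_1}\le r_1$. For a power series in $z$ with scalar or matrix
coefficients, let $\|\cdot\|_1$ denote the sum of the operator norms of
its coefficients. This norm is submultiplicative.

\smallskip
\noindent\emph{Ratios of neighbors.}
Let $\lambda^*$ be a neighbor of $\lambda$, and put
$H^*:=H_{\lambda^*}(\,\cdot\,;\hbar)$. By \eqref{eq:H-rows}, the ratio
$H^*/H_\lambda$ is a product of two factors $1+O(\hbar)$ for
$\dist(x,I)>\kappa$. Thus $\|H_\lambda+\zeta(H^*-H_\lambda)\|\le M$ for
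all complex $\zeta$ with $|\zeta|\le c/\hbar$. On this disc, the vector
$(F_s)_{s\le K}$ is a holomorphic function of $\zeta$, and its $\ell^1$
norm is at most $Cr_1$ by Lemma~\ref{lem:majorant}. The Schwarz lemma
gives
\[
 \sum_{s\le K}|F_s(H^*,t,\hbar)-F_s(H_\lambda,t,\hbar)|\le Cr_1\hbar .
\]
By Proposition~\ref{prop:flow}, it follows that
\begin{equation}\label{eq:ratio}
 \Bigl\|\Bigl[\frac{Z_{\lambda^*}(z\circ t;\hbar)}
                   {Z_\lambda(z\circ t;\hbar)}\Bigr]_{\le K}\Bigr\|_1
   \le e^{Cr_1\sqrt n},
\end{equation}
where the bracket denotes truncation to degrees at most $K$. The constant
$C$ does not depend on $r_1$.

\smallskip
\noindent\emph{An approximate inverse.}
Evaluate symmetric functions at $p_1=\sqrt n$ and $p_j=\sqrt n\,z^jt_j$ for
$j\ge2$. Consider the $2N\times N$ matrix
\[
 J(z):=(h_{a-m})_{0\le a<2N,\ 0\le m<N}.
\]
Up to sign, its maximal minors are the Schur functions of the partitions
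contained in $(N^N)$. Let $P$ be the $N\times2N$ matrix that selects the
rows $\ell_1,\ldots,\ell_N$, so that $\det PJ=\pm s_\lambda$.

Let $\mathsf S$ be the lower shift on $\CC^{2N}$. Then $J(z)=T(z)J(0)$,
where
\[
 T(z):=\exp\Bigl(\sqrt n\sum_{j\ge2}\frac{t_jz^j}j\,\mathsf S^j\Bigr),
 \qquad \|T^{\pm1}\|_1\le e^{r_1\sqrt n}.
\]
Let $\Pi_0$ be the orthogonal projection onto the column space of $J(0)$.
Then $\Pi(z):=T(z)\Pi_0T(z)^{-1}$ is a projection onto the column space of
$J(z)$, and $\|\Pi\|_1\le e^{2r_1\sqrt n}$.

The formal series $E:=J(PJ)^{-1}$ satisfies $PE=1$ and $(1-\Pi)E=0$. By
Cramer's rule, its entries outside the selected rows are
$\pm s_{\lambda^*}/s_\lambda$ for neighbors $\lambda^*$. Let $\widetilde E$
be the truncation of $E$ to degrees at most $K$. Then $P\widetilde E=1$,
and \eqref{eq:move} and \eqref{eq:ratio} give
\[
 \|\widetilde E\|_1\le2N^2e^{(L+Cr_1)\sqrt n}.
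\]
The entire function $(1-\Pi)\widetilde E$ has no terms of degree at most
$K$. For $|z|\le1/\rho_1$, its operator norm is therefore at most
\[
 4N^2\exp\bigl\{(L+Cr_1-\kappa\log\rho_1)\sqrt n\bigr\}.
\]
By \eqref{eq:parameters}, we can fix $r_1$ so that this tends to zero.
For large $n$, the matrix
$P\Pi\widetilde E=1-P(1-\Pi)\widetilde E$ is then invertible. The columns
of $\Pi\widetilde E$ lie in the column space of $J(z)$, so $PJ(z)$ is
invertible as well. Taking $z=1/\rho_1$, we conclude that
\begin{equation}\label{eq:nonzero}
 Z_\lambda(t)\ne0\qquad\text{whenever}\quad\|t\|_{\rho_1^2}\le r_1 .
\end{equation}

\smallskip
\noindent\emph{The expansion.}
Now let $\|t\|_\rho\le r_1$. By \eqref{eq:nonzero}, the polynomial
$Z_\lambda(z\circ t)$ has no zeros with $|z|\le\rho_1$. Its degree is at
most $n$, so the coefficient of $z^s$ in its logarithm is at most
$n\rho_1^{-s}$ in absolute value. Hence the series in
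Proposition~\ref{prop:flow} converges at $z=1$, and its terms with $s>K/2$
sum to $O(e^{-c\sqrt n})$. The same is true of the corresponding terms of
$n\Phi_0$ and $\Phi_1$. For $s\le K/2$, the bound \eqref{eq:Fs-decay} and
evenness in $\hbar$ give
\[
 F_s=F_s\big|_{\hbar=0}+\hbar^2\,[\hbar^2]F_s+O(\hbar^4s^4\rho_1^{-s}).
\]
Summing over $s$ and multiplying by $n$ proves \eqref{eq:logZ}.
\end{proof}

\section{A Gaussian integral}\label{sec:integral}

We write the normalized multiplicity as a Gaussian expectation of a
product of the polynomials $Z_\lambda$. Two general estimates follow. The
first bounds the part of such an expectation away from the origin. The
second evaluates the remaining part at a complex saddle point.

Throughout, $\lambda\vdash n$ and $\mu^i\vdash k_i$, where
$k_1+\dots+k_m=n$. Put $\theta_i:=k_i/n$ and
\begin{equation}\label{eq:R}
 R:=\frac{c^\lambda_{\mu^1\cdots\mu^m}}{f^\lambda}
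     \prod_{i=1}^m\frac{k_i!}{f^{\mu^i}} .
\end{equation}

\subsection{The representation}
Fix $0<b<1$. Let $\cE$ be the Hilbert space of complex sequences
$g=(g_1;\,g_2,g_2';\,g_3,g_3';\ldots)$ with norm
\[
 \|g\|^2:=b|g_1|^2+\sum_{j\ge2}b^j\bigl(|g_j|^2+|g_j'|^2\bigr).
\]
We write $g\cdot h$ for the unweighted bilinear product, $|g|_2$ for the
unweighted $\ell^2$ norm, and $\hat g$ for $g$ with its first coordinate
set to zero. Let $\bg$ be the random element of $\cE$ whose coordinates
are independent real centered normal variables of variance $1/n$. Fix
$c_1>0$ with $(1+2c_1)b<1$. The weights are summable, so
\begin{equation}\label{eq:moment}
 \EE\exp\bigl\{n(\tfrac12+c_1)\|\bg\|^2\bigr\}\le C
\end{equation}
with $C$ independent of $n$.

Let $y=y(g_1)$ be the increasing solution of $\psi(y)=g_1^2/2$. It maps
$\mathbb R$ onto $(0,\infty)$, is holomorphic near zero, and satisfies
$y(0)=y'(0)=1$. Given $\gamma>0$, put
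$\zeta_j^\pm:=(g_j\pm\sqrt{-1}\,g_j')/\sqrt2$ and
\begin{equation}\label{eq:uv}
 u_j:=\sqrt j\,\gamma^jy^{-j/2}\zeta_j^-,\qquad
 v_j:=\sqrt j\,\gamma^{-j}y^{-j/2}\zeta_j^+,\qquad
 v^i_j:=\theta_i^{(j-1)/2}v_j .
\end{equation}
The free parameter $\gamma$ lets $\lambda$ share the exponential decay
that comes from $\theta_i<1$. Define
\[
 \cZ(g):=Z_\lambda(u)\prod_{i=1}^mZ_{\mu^i}(v^i).
\]

\begin{lemma}\label{lem:representation}
For every $\gamma>0$,
\[
 R=\frac{\sqrt{2\pi n}\,(n/e)^n}{n!}\;\EE\bigl[y'(\bg_1)\,\cZ(\bg)\bigr].
\]
\end{lemma}
\begin{proof}
Define numbers $\Sigma^*(\eta)$ by
\[
 \prod_i\sum_\eta\frac{\Sigma_{\mu^i}(\eta)}{z_\eta}\,p_\eta
   =\sum_\eta\frac{\Sigma^*(\eta)}{z_\eta}\,p_\eta .
\]
The functions $p_\eta p_1^{n-|\eta|}$ are orthogonal for the Hall inner
product, with squared norms $z_\eta(n-|\eta|)!$. By \eqref{eq:frobenius},
\[
 R=\sum_{|\eta|\le n}
    \frac{\Sigma_\lambda(\eta)\,\Sigma^*(\eta)}{z_\eta\,(n)_{|\eta|}} .
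\]
By \eqref{eq:Z}, we have $Z_{\mu^i}(v^i)=Z_{\mu^i}(v;n^{-1/2})$. Given
$\bg_1$, the expectation of $u_\eta v_{\eta'}$ is
$z_\eta n^{-\ell(\eta)}y^{-|\eta|}$ if $\eta=\eta'$, and is zero otherwise.
So the conditional expectation of $\cZ$ is the displayed sum with
$(ny)^{|\eta|}$ in place of $(n)_{|\eta|}$. Finally, for $s\le n$,
\[
 \frac1{(n)_s}=\frac{n^{n+1}e^{-n}}{n!}
    \int_0^\infty(ny)^{-s}e^{-n\psi(y)}\,dy .
\]
The substitution $y=y(g_1)$ completes the proof.
\end{proof}

\subsection{The tail}
\begin{lemma}\label{lem:tail}
Let $0<y_0<1$ and $c_0>0$. Let $\varphi\ge0$ vanish on $[y_0,\infty)$ and
satisfy $\psi-\varphi\ge c_0$ on $(0,y_0)$. There are $c,C>0$ such that,
for all $0<r\le1$,
\[
 \EE\Bigl[\one_{\|\bg\|\ge r}\;y'(\bg_1)
    \exp\bigl\{n\varphi(y)+\tfrac n2\|\hat\bg\|^2\bigr\}\Bigr]
  \le C\sqrt n\,e^{-cnr^2}.
\]
\end{lemma}
\begin{proof}
The variables $\bg_1$ and $\hat\bg$ are independent, and on the given event
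either $|\bg_1|\ge r/2$ or $\|\hat\bg\|\ge r/2$. For $s\ge0$,
equation~\eqref{eq:moment} gives
$\EE[\one_{\|\hat\bg\|\ge s}\,e^{n\|\hat\bg\|^2/2}]\le Ce^{-c_1ns^2}$. Since
$e^{\varphi-\psi}$ is integrable, we also have
\begin{align*}
 \EE\bigl[\one_{|\bg_1|\ge s}\,y'e^{n\varphi(y)}\bigr]
   &=\sqrt{\frac n{2\pi}}\int_{\psi(y)\ge s^2/2}e^{-n(\psi-\varphi)}\,dy\\
   &\le C\sqrt n\,e^{-(n-1)\min(c_0,\,s^2/2)} .
\end{align*}
Use one of these bounds with $s=r/2$ and the other with $s=0$.
\end{proof}

\subsection{The saddle point}
The next lemma is a complex version of Laplace's method for Gaussian
measures; compare \cite{ER82}. Derivatives are measured in the norm of
$\cE$. Given $r$, fix a smooth function $0\le\chi\le1$ of $\|g\|$ that
equals one for $\|g\|\le r$ and vanishes for $\|g\|\ge2r$.

\begin{lemma}\label{lem:saddle}
For every $0<r\le1$, there is $\alpha_0=\alpha_0(b,r)>0$ with the following
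property. Let $W$ be holomorphic on $\{\|g\|<4r\}$, and suppose that
\begin{equation}\label{eq:hypotheses}
 W(0)=0,\qquad \alpha:=\|W'(0)\|\le\alpha_0,\qquad
 |W''(g)[h,h]|\le\|h\|^2
\end{equation}
on this ball. Then $S(g):=W(g)-\frac12g\cdot g$ has exactly one critical
point $g_*$ with $|g_*|_2\le r$. It satisfies $|g_*|_2\le C\alpha$ and
$|S(g_*)|\le C\alpha^2$. For every bounded holomorphic function $A$ on the
same ball,
\[
 \EE\bigl[\chi Ae^{nW}(\bg)\bigr]=e^{nS(g_*)}
   \Bigl(\frac{A(g_*)}{\det(1-W''(g_*))^{1/2}}
         +O\Bigl(\frac{\sup|A|}n\Bigr)\Bigr).
\]
Here $\log\det(1-W''):=-\sum_{d\ge1}\tr\bigl((W'')^d\bigr)/d=O(1)$, and all
constants depend only on $b$ and $r$.
\end{lemma}
\begin{proof}
By polarization, $|W''[h,h']|\le\|h\|\|h'\|$. As an operator on $\ell^2$,
the Hessian therefore has norm at most $b$, and its trace norm is at most
the sum of the weights. This proves the assertion about the determinant.
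For small $\alpha_0$, it also shows that $g\mapsto\nabla W(g)$ is a
contraction of the $\ell^2$ ball of radius $r$. Its fixed point is $g_*$,
and $|g_*|_2\le\alpha/(1-b)$. The bound on $S(g_*)$ follows. Note that
$g\mapsto g\cdot g_*=W'(g_*)g$ is a linear functional on $\cE$ of norm at
most $C\alpha$.

For $0\le\tau\le1$, put
\[
 \Psi_\tau(g):=(Ae^{nW})(g+\tau g_*)\,
   \exp\bigl\{-n\tau\,g\cdot g_*-\tfrac n2\tau^2g_*\cdot g_*\bigr\}.
\]
Let $\partial_*$ be the derivative in the direction $g_*$, extended
complex-linearly from real directions. Then
$\partial_\tau\Psi_\tau=\partial_*\Psi_\tau-n(g\cdot g_*)\Psi_\tau$. Gaussian
integration by parts gives
\[
 \partial_\tau\,\EE[\chi\Psi_\tau]=-\EE[(\partial_*\chi)\Psi_\tau].
\]
The right side involves only $r\le\|g\|\le2r$, where
$|\Psi_\tau|\le\sup|A|\,\exp\{\frac n2\|g\|^2+C\alpha n\}$. By
\eqref{eq:moment}, it is $O(\sup|A|\,e^{-c_1r^2n+C\alpha n})$. For small
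$\alpha_0$, this is exponentially small compared with
$\sup|A|\,|e^{nS(g_*)}|$. We may thus replace $\Psi_0$ by
\[
 \Psi_1(g)=e^{nS(g_*)}A(g_*+g)\,e^{n\widetilde W(g)},
\]
where $\widetilde W(g):=W(g_*+g)-W(g_*)-W'(g_*)g$.

Put $Q(g):=\frac12W''(g_*)[g,g]$. Both $|Q|$ and $|\widetilde W|$ are at most
$\frac12\|g\|^2$. By Taylor's formula and Cauchy's estimates, for
$\|g\|\le2r$,
\begin{multline*}
 A(g_*+g)\,e^{n\widetilde W}
  =e^{nQ}\Bigl(A(g_*)+A'(g_*)g+\tfrac n6A(g_*)W'''(g_*)[g,g,g]\Bigr)\\
   +O\Bigl(\sup|A|\,\bigl(\|g\|^2+n\|g\|^4+n^2\|g\|^6\bigr)
           e^{n\|g\|^2/2}\Bigr).
\end{multline*}
The two odd terms have zero expectation against $\chi$. By
\eqref{eq:moment}, the remainder contributes $O(\sup|A|/n)$, and removing
$\chi$ from the first term costs an exponentially small amount. Finally,
$\EE\,e^{nQ(\bg)}=\det(1-W''(g_*))^{-1/2}$. This is the usual Gaussian
integral in finitely many variables, and \eqref{eq:moment} justifies the
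passage to the limit.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We insert Theorem~\ref{thm:zeros} into Lemma~\ref{lem:representation}.
For each of the two asymptotic formulas, it remains to check the
hypotheses \eqref{eq:hypotheses} and to show that the tail is negligible.
The other results follow by examining the critical value more closely.

\subsection{The functions $\cF_0$ and $\cF_1$}\label{subsec:F01}
Recall $\Phi_0,\Phi_1$ from \eqref{eq:Phi}, and $u,v,v^i$ from
\eqref{eq:uv}. Put
\[
 W(g):=\Phi_0(H_\lambda,u)+\sum_i\theta_i\,\Phi_0(H_{\mu^i},v^i).
\]
In the variables $u,v,y$, the action of Lemma~\ref{lem:saddle} is
\begin{equation}\label{eq:action}
 S=\Phi_0(H_\lambda,u)+\sum_i\theta_i\,\Phi_0(H_{\mu^i},v^i)
     -\sum_{j\ge2}\frac{y^ju_jv_j}j-(y-1-\log y).
\end{equation}
With everything evaluated at its critical point $g_*$, we define
\begin{equation}\label{eq:F01}
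 \begin{aligned}
 \cF_0&:=S,\\
 \cF_1&:=\Phi_1(H_\lambda,u)+\sum_i\Phi_1(H_{\mu^i},v^i)
          +\log y'-\tfrac12\log\det(1-W'').
 \end{aligned}
\end{equation}
By \eqref{eq:H-profile}, these numbers depend only on the profiles and
the proportions. They are real. Indeed, let $\iota$ conjugate all
coordinates of $g$ and change the signs of the primed ones. Then $\iota$
conjugates $u,v,y$ and $W$. By uniqueness it fixes $g_*$, so $u,v,y$ and
the traces of the powers of $W''$ are real there.

Suppose that, on the ball $\|g\|<4r$, the function $y$ is holomorphic
with $|y'-1|\le1/2$, Theorem~\ref{thm:zeros} applies to every factor of
$\cZ$, and \eqref{eq:hypotheses} holds. Then
\[
 A:=y'\cZ e^{-nW}
   =y'\exp\Bigl\{\Phi_1(H_\lambda,u)+\sum_i\Phi_1(H_{\mu^i},v^i)
       +O(1/n)\Bigr\}
\]
is holomorphic and bounded. Lemmas~\ref{lem:representation}
and~\ref{lem:saddle} and Stirling's formula give
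\begin{equation}\label{eq:reduction}
 R=e^{n\cF_0+\cF_1}\bigl(1+O(1/n)\bigr)+O(\mathcal T(r)),
 \qquad |\cF_0|\le C\alpha^2,
\end{equation}
where $\cF_1=O(1)$ and
\[
 \mathcal T(r):=\EE\bigl[\one_{\|\bg\|\ge r}\;y'(\bg_1)\,|\cZ(\bg)|\bigr].
\]

\subsection{Two factors}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\mu^1:=\mu$ and $\mu^2:=\nu$. Define $0<\gamma<1$ by
$\gamma^8:=\theta_0^2+(1-\theta_0)^2$, and put $b:=\gamma$ and
$\rho:=\gamma^{-1/4}$. For $j\ge2$,
\begin{equation}\label{eq:q}
 \theta_i^j\le q_j\le q_2^{j/2}\le\gamma^{4j}.
\end{equation}
Apply Theorem~\ref{thm:zeros}(a) with this $\rho$, and take $\beta$ as in
Lemma~\ref{lem:quadratic}. Recall from \eqref{eq:mode-bound} that
$\|\ba\|=O(\eps)$.

\smallskip
\noindent\emph{Near the origin.}
We have $|\zeta_j^\pm|\le\gamma^{-j/2}\|g\|$. By \eqref{eq:uv} and
\eqref{eq:q}, both $\rho^j|u_j|$ and $\rho^j|v_j^i|$ are at most
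$C\sqrt j\,\gamma^{j/4}|y|^{-j/2}\|g\|$. So near $g=0$, the sequences $u$
and $v^i$ are holomorphic functions of $g$ for the norm
$\|\cdot\|_\rho$, and have norm $O(\|g\|)$. Thus $W$ is a bounded holomorphic
function of $(\ba,g)$ on a fixed complex neighborhood of zero, uniformly in
$\theta$. Lemma~\ref{lem:quadratic} gives
\begin{equation}\label{eq:W-quadratic}
 W=\sum_{j\ge2}\Bigl(a_j(\lambda)u_j+\tilde a_jv_j
      -\frac{u_j^2+q_jv_j^2}{2j}\Bigr)
    +O\bigl((\|\ba\|+\|g\|)^3\bigr),
\end{equation}
where $\tilde a_j:=\sum_i\theta_i^{(j+1)/2}a_j(\mu^i)=m_j/\sqrt{jn}$. Within
the stated error, we may set $y=1$ in the sum.

It follows that $\alpha=O(\|\ba\|)$. At $\ba=0$, it also follows from
\eqref{eq:q} that
\[
 |W''(0)[g,g]|\le\sum_{j\ge2}\gamma^{2j}
     \bigl(|\zeta_j^-|^2+|\zeta_j^+|^2\bigr)\le\gamma^2\|g\|^2 .
\]
Since $\gamma<1$, we can fix $r>0$ so that all the assumptions of
Section~\ref{subsec:F01} hold for every sufficiently small $\eps$.
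Moreover, \eqref{eq:hypotheses} holds for all small complex $\ba$. The
fixed point $g_*$ depends holomorphically on $\ba$. Hence $\cF_0$ and
$\cF_1$ are bounded and holomorphic on a fixed ball.

\smallskip
\noindent\emph{Away from the origin.}
Let $g$ be real, so that $|\zeta_j^\pm|^2=(g_j^2+g_j'^2)/2$. Apply
Lemma~\ref{lem:cauchy} to the three factors of $\cZ$, each time with
$\sigma:=\min(1,y/\gamma)$. By \eqref{eq:q},
\[
 \frac{\sigma^j|u_j|^2}j\le\gamma^j|\zeta_j^-|^2,\qquad
 \sum_i\theta_i\,\frac{\sigma^j|v_j^i|^2}j
   \le q_j\gamma^{-3j}|\zeta_j^+|^2\le\gamma^j|\zeta_j^+|^2 .
\]
Writing $\varphi(y):=\psi(\sigma)$, and recalling that $D$ is the sum of
the three dimension deficits, we obtain
\[
 |\cZ(g)|\le8n^{3/4}
   \exp\bigl\{D+n\varphi(y)+\tfrac n2\|\hat g\|^2\bigr\}.
\]
Here $\varphi=0$ for $y\ge\gamma$. For $y<\gamma$, we have
$\psi(y)-\varphi(y)=y-y/\gamma-\log\gamma\ge\psi(\gamma)>0$.
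Lemma~\ref{lem:tail} therefore gives
\begin{equation}\label{eq:tail-two}
 \mathcal T(r')\le Cn^2e^{D-cnr'^2}\qquad(0<r'\le1).
\end{equation}
By (P1), the ratio $D/n$ is arbitrarily small when $\eps$ is small and $n$
is large. So is $|\cF_0|=O(\eps^2)$. Since $r$ is already fixed, we can
choose $\eps$ so that $\mathcal T(r)$ is exponentially smaller than
$e^{n\cF_0}$. Now \eqref{eq:reduction} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
The point $g_*$ is holomorphic in $\ba$ and vanishes at $\ba=0$. So, up to
$O(\|\ba\|^3)$, the value $\cF_0$ is the critical value of the quadratic
part of $S$. By \eqref{eq:action} and \eqref{eq:W-quadratic}, this part is
\[
 -\frac{g_1^2}2+\sum_{j\ge2}\Bigl(a_ju_j+\tilde a_jv_j
     -\frac{u_j^2+2u_jv_j+q_jv_j^2}{2j}\Bigr),
 \qquad a_j:=a_j(\lambda).
\]
Its critical point satisfies $g_1=0$, $u_j+v_j=ja_j$ and
$u_j+q_jv_j=j\tilde a_j$. Therefore
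\[
 \cF_0=\sum_{j\ge2}\frac j2
    \Bigl(a_j^2-\frac{(a_j-\tilde a_j)^2}{1-q_j}\Bigr)+O(\|\ba\|^3).
\]
At $\ba=0$, the $j$th block of $1-W''$ has determinant $1-q_j$, and the
other terms of $\cF_1$ vanish. Hence
\[
 \cF_1=-\frac12\sum_{j\ge2}\log(1-q_j)+O(\|\ba\|).
\]
Substitute both expressions into \eqref{eq:main}, and use
$\|\ba\|\le n\|\ba\|^3+n^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Let $\lambda\vdash n$ be Plancherel distributed. We claim that, for every
$\rho>1$,
\begin{equation}\label{eq:tight}
 \sqrt n\,\sup_{j\ge2}\rho^{-3j}|a_j(\lambda)|
 \quad\text{is bounded in probability.}
\end{equation}
By (P3), we may assume that $\lambda$ is $\eps$-round, with $\eps$ small in
terms of $\rho$. Put $H:=H_\lambda$ and $\mathsf r_j:=-j^{-1}\res H^j$.
Compare the coefficients of $t_j$ in \eqref{eq:logZ}, using
\eqref{eq:Z}, \eqref{eq:Phi-second} and Cauchy's estimate. For all $j\ge2$,
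this gives
\[
 \sqrt n\,\mathsf r_j=n^{-j/2}\,\Sigma_\lambda(j)+O(j\rho^jn^{-1/2}).
\]
Column orthogonality gives $\EE\,\Sigma_\lambda(j)^2=j\,(n)_j\le jn^j$. So
$\sqrt n\sum_{j\ge2}|\mathsf r_j|\rho^{-2j}$ is bounded in probability.

Since $H=x-1/x+O(x^{-2})$, Lagrange inversion gives
\[
 w+\frac1w=x=H+\frac1H+\sum_{j\ge2}\mathsf r_jH^{-j}
\]
near infinity. On the region $|w|\ge\rho^3$, the ratio $H/w$ is close to
one and $|H|\ge\rho^2$, so the identity persists there. It can be
rewritten as
\[
 (w-H)\Bigl(1-\frac1{wH}\Bigr)=\sum_{j\ge2}\mathsf r_jH^{-j}.
\]
Thus $\sqrt n\,\sup_{|w|=\rho^3}|\log(H/w)|$ is bounded in probability.
Cauchy's estimate in \eqref{eq:H-modes} proves \eqref{eq:tight}.

Apply \eqref{eq:tight} to all three partitions, with $\rho$ close to one.
Then $\sqrt n\,\|\ba\|$ is bounded in probability, and the error in
\eqref{eq:gauss} tends to zero in probability. By \eqref{eq:q}, the
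logarithm of the $j$th factor in \eqref{eq:gauss} is
\[
 O\bigl(\gamma^{2j}(1+\xi_j(\lambda)^2+\xi_j(\mu)^2+\xi_j(\nu)^2)\bigr).
\]
So the product over $j>J$ tends to one in probability as $J\to\infty$,
uniformly in large $n$. The same bound shows that the limiting product
converges almost surely to a positive number. Kerov's theorem in (P3)
handles the factors with $j\le J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deficits}]
We keep the notation of the proof of Theorem~\ref{thm:main}. By
\eqref{eq:R},
\[
 \delta(\lambda;\mu,\nu)=D-\log R .
\]
By (P2), we have $D\ge c\sqrt n$. By (P1), we may assume that $D\le r^2n$.

For complex $g$ with $\|g\|\le r$, equation~\eqref{eq:logZ} and
Lemma~\ref{lem:cauchy} with $\sigma=1$ give
$\operatorname{Re}W(g)\le2D/n+C\|g\|^2$ for large $n$. By
\eqref{eq:hypotheses}, a bound of the same form holds for
$\operatorname{Re}W'(0)g$. Taking $\|g\|=\sqrt{D/n}$, we find
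\[
 \alpha\le C\sqrt{D/n}.
\]
Hence $|\log R|\le Cn\alpha^2+O(1)\le CD$, which proves the upper bound.

For the lower bound, put $r':=c'\sqrt{D/n}$ with a small constant $c'>0$.
For $\|g\|\le r'$, we have $n|W(g)|\le n(\alpha r'+r'^2/2)\le D/2$. Use
this inside the ball of radius $r'$, and use \eqref{eq:tail-two} outside
it. Lemma~\ref{lem:representation} gives
\[
 R\le Ce^{D/2}+Cn^2e^{(1-cc'^2)D}.
\]
Since $\log n=o(D)$, it follows that $D-\log R\ge cD$ for large $n$.
\end{proof}

\subsection{Many factors}
\begin{proof}[Proof of Theorem~\ref{thm:many}]
Take $\rho$ and $r_1$ from Theorem~\ref{thm:zeros}(b). Put $b:=1/2$ and
$\gamma:=\theta_*^{1/8}$, where $\theta_*$ will be small in terms of $B$.
For $j\ge2$, we have
$\theta_i^{(j-1)/2}\le\theta_*^{j/4}=\gamma^{2j}$. By \eqref{eq:uv},
\begin{equation}\label{eq:small-arguments}
 \|u\|_\rho,\ \|v^i\|_\rho\le C\gamma^2\|\hat g\|
 \qquad\text{whenever }|y|\ge1/4,
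\end{equation}
where $C$ depends only on $B$. Fix $r$ so that $y$ is holomorphic for
$\|g\|<8r$, with $|y-1|\le1/2$ and $|y'-1|\le1/2$. For small $\theta_*$,
Theorem~\ref{thm:zeros} applies to all factors on this ball, and
$|W|\le C\gamma^2$ there. Cauchy's estimates give \eqref{eq:hypotheses}
with $\alpha\le C\gamma^2$. Thus \eqref{eq:reduction} holds with
$|\cF_0|\le C\gamma^4$.

It remains to bound the tail. Let $\mu\vdash k$ be $B$-balanced, with $k$
large, and let $0<\|t\|_\rho<\infty$. The polynomial $z\mapsto Z_\mu(zt)$
has degree at most $k$ and constant term one. It has no zeros with
$|z|\le r_1/\|t\|_\rho$. Factoring it gives
\begin{equation}\label{eq:global}
 |Z_\mu(t)|\le\exp\{k\|t\|_\rho/r_1\}.
\end{equation}
The polynomial $z\mapsto Z_\mu(z\circ t)$ also has degree at most $k$. By
the maximum principle at infinity, for $z\ge1$ its absolute value is at
most $z^k$ times the right side of \eqref{eq:global}.

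For real $g$ with $y\ge1/4$, apply \eqref{eq:global} and
\eqref{eq:small-arguments} to each factor of $\cZ$. For $y<1/4$, the
arguments $u,v^i$ are obtained from their values at $y=1/4$ by the
dilation $z=(4y)^{-1/2}$. In both cases,
\[
 |\cZ(g)|\le\exp\bigl\{n\varphi(y)+C\gamma^2n\|\hat g\|\bigr\}
   \le\exp\bigl\{C\gamma^4n+n\varphi(y)+\tfrac n2\|\hat g\|^2\bigr\},
\]
where now $\varphi(y):=\max(0,-\log(4y))$. For $y<1/4$, we have
$\psi(y)-\varphi(y)\ge\log4-1>0$. Lemma~\ref{lem:tail} gives
\[
 \mathcal T(r)\le C\sqrt n\,\exp\{C\gamma^4n-cr^2n\}.
\]
If $\theta_*$ is small enough in terms of $B$, this is exponentially
smaller than $e^{n\cF_0}$. Equation~\eqref{eq:reduction} completes the
proof.
\end{proof}

\end{document}
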